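\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\pw}[2]{\langle #1\rangle_{#2}}

\title{Irreducibility of shifted multiplicative subgroups\\ in arbitrary finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

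\begin{abstract}
Kim, Yip, and Yoo showed that $(G-\lambda)\setminus\{0\}$ is not a nontrivial product set when $G$ is a proper multiplicative subgroup of a prime field and $\lambda\in G$. Generalizing a conjecture of S\'ark\"ozy, they conjectured the same for every $\lambda\neq0$ and every subgroup of fixed index in a sufficiently large finite field. We prove this conjecture, together with its additive counterpart. The main step shows that a sumset of two sets of size $q^{1/2-c}$ can lie in $G$ only because of a subfield of order $\sqrt q$. This extends to all finite fields the power saving recently obtained by Cochrane for prime fields. For all but finitely many primes, we also remove the hypothesis $\lambda\in G$ with no restriction on the index.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $q=p^k$ is a power of a prime $p$, and $\F_q^*$ is the multiplicative group of the field $\F_q$. The sets $A+B$, $A-B$, $AB$, and $A/B$ consist of all sums, differences, products, and ratios of an element of $A$ and an element of $B$. A decomposition $S=A+B$ or $S=AB$ is \emph{nontrivial} if $|A|,|B|\ge2$.

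S\'ark\"ozy conjectured that for large $p$ the quadratic residues modulo $p$ have no nontrivial additive decomposition \cite{S12}, and that their nonzero shifts, with $0$ removed, have no nontrivial multiplicative decomposition \cite{S14}. Both conjectures have been extended to subgroups of fixed index in arbitrary finite fields.

\begin{conjecture}[{Kim, Yip, and Yoo \cite[Conjecture 1.9]{KYY}}]\label{conj:mult}
Fix $d\ge2$. If $q\equiv1\pmod d$ is a large enough prime power, $G\le\F_q^*$ has index $d$, and $\lambda\in\F_q^*$, then $(G-\lambda)\setminus\{0\}$ is not a nontrivial product set.
\end{conjecture}

\begin{conjecture}[{see \cite[Conjecture 1.2]{KYY26}}]\label{conj:add}
Fix $d\ge2$. If $q\equiv1\pmod d$ is a large enough prime power and $G\le\F_q^*$ has index $d$, then $G$ is not a nontrivial sumset.
\end{conjecture}

Over prime fields the additive problem is solved. Following Hanson and Petridis \cite{HP}, Kalmynin \cite{Kal} settled the case of quadratic residues, and Rudnev and Tyrrell \cite{RT} treated all proper subgroups; see also \cite{CYY}. For other finite fields, partial results were obtained by Shparlinski \cite{Shp} and Yip \cite{Yip}. The multiplicative analogue of Kalmynin's theorem is the following.

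\begin{theorem}[{Kim, Yip, and Yoo \cite[Theorem 1.10]{KYY26}}]\label{thm:KYY}
If $p$ is an odd prime, $G$ is a proper subgroup of $\F_p^*$, and $\lambda\in G$, then $(G-\lambda)\setminus\{0\}$ is not a nontrivial product set.
\end{theorem}

For $\lambda\notin G$ the same paper gives decompositions in $\F_{11}$ and $\F_{19}$. By \cite[Theorem 1.1]{KYY}, any decomposition $AB=G-\lambda$ in a prime field with $\lambda\in\F_p^*\setminus G$ satisfies
\begin{equation}\label{eq:KYY}
|G|\le|A||B|\le|G|+\min\{|A|,|B|\}-1,
\end{equation}
and Yoo \cite{Yoo} proved that a nontrivial one attains the upper bound only if $p=11$. Very recently, Cochrane passed the square-root barrier for sumsets in prime fields.

\begin{theorem}[{Cochrane \cite[Proposition 1.3]{Coc}}]\label{thm:Coc}
If $G$ is a proper subgroup of $\F_p^*$ and $A+B\subseteq G\cup\{0\}$, then $\min\{|A|,|B|\}<10|G|^{2/5}$.
\end{theorem}

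Although this is not stated in \cite{Coc}, Theorem~\ref{thm:Coc} and known size estimates already imply Conjecture~\ref{conj:mult} for prime $q$. Its proof uses derivatives whose order exceeds $\sqrt{|G|}$ but is less than $p$, so it does not carry over to fixed index in other fields. Our main result covers every finite field.

\begin{theorem}\label{thm:main}
Conjectures~\ref{conj:mult} and~\ref{conj:add} are true.
\end{theorem}

In fields of square order, Conjecture~\ref{conj:mult} is only one element away from being false. Let $q=r^2$ and $d\mid r+1$, so that $\F_r^*\subseteq G$, and let $\lambda\in\F_q^*\setminus G$. A line $\ell=\iota+\F_r$ with $\iota\notin\F_r$ meets each nontrivial coset of $\F_r^*$ exactly once. Hence
\[
A=-\lambda\ell,\quad B=\{1/y:y\in\ell\cap\lambda G\}\qquad\text{satisfy}\qquad AB=(G\cup\{0\})-\lambda.
\]

We deduce Theorem~\ref{thm:main} by showing that all large configurations come from a subfield in this way. For $q=r^2$, a \emph{circle} is the image of $\F_r\cup\{\infty\}$ under an element of $\mathrm{PGL}_2(\F_q)$. Three distinct points lie on exactly one circle, and the circles through $\infty$ are the affine $\F_r$-lines with $\infty$ added.

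\begin{theorem}\label{thm:structure}
For each $d\ge2$ there is $c>0$ such that the following holds for all large enough prime powers $q\equiv1\pmod d$. Let $G\le\F_q^*$ have index $d$, and let $U,B\subseteq\F_q$ satisfy $|U|,|B|\ge q^{1/2-c}$. If $B-U$ lies in a coset of $G$, then $q=r^2$ with $d\mid r+1$, and some circle contains all but at most $q^{1/9}$ elements of $U\cup B$.
\end{theorem}

Splitting a clique into two halves, we see that the Paley graph of nonsquare order $q$ has clique number $O(q^{1/2-c})$, uniformly in the characteristic.

Our last result removes the hypothesis $\lambda\in G$ from Theorem~\ref{thm:KYY} while allowing every index.

\begin{theorem}\label{thm:prime}
There is an absolute constant $p_0$ such that, for every prime $p>p_0$, every proper subgroup $G$ of $\F_p^*$, and every $\lambda\in\F_p^*$, the set $(G-\lambda)\setminus\{0\}$ is not a nontrivial product set.
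\end{theorem}

We have not computed the constants in these theorems. In particular, we do not decide whether $11$ and $19$ are the only exceptional primes.

For prime $q$, Theorem~\ref{thm:structure} is contained in Theorem~\ref{thm:Coc}. For $k\ge2$ we split the exponent $|G|$ at a power of $p$ near $\sqrt q$, in the spirit of Bombieri's form of Stepanov's method \cite{Bom}. Comparing dimensions of spaces of functions then places many of the points $(u,u^r)$, where $r=p^{\lfloor k/2\rfloor}$, on a curve of small degree. In large characteristic we borrow from \cite{Coc} the use of pairs of points, the recurrence behind Lemma~\ref{lem:rec}, and, for $k=2$, a concluding Wronskian argument. A relation with a power of Frobenius also arises, by a different route, in the work of Cochrane, Cochrane, and Spencer \cite{CCS} on $|G+G|$. The main step of Theorem~\ref{thm:prime} is a small modification of the argument in \cite{Coc}.

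\subsection*{Organization of the paper}
Section~\ref{sec:spaces} contains four lemmas on spaces of functions. We construct the curve in Section~\ref{sec:curve} and complete the proof of Theorem~\ref{thm:structure} in Section~\ref{sec:structure}. Theorems~\ref{thm:main} and~\ref{thm:prime} are proved in Sections~\ref{sec:main} and~\ref{sec:prime}.

\section{Products of spaces of functions}\label{sec:spaces}

Let $K$ be an algebraic closure of $\F_p$ and $\Omega$ a finite set. A \emph{space} is a subspace of the algebra $K^\Omega$, and $\cM\cN$ is the span of all products of an element of $\cM$ and an element of $\cN$. For $f,g\in K^\Omega$ we use the following spaces:
\begin{itemize}
\item $\pw fN$ is spanned by $1,f,\dots,f^{N-1}$;
\item $L_E(f)$ is spanned by the coefficients of $(X-f)^E\in K^\Omega[X]$;
\item $H_E(f,g)$ is spanned by the coefficients of $(X-f)^E(X-g)^E$.
\end{itemize}
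Let $\nu(E)$ be the number of $i$ with $p\nmid\binom Ei$. By Lucas's theorem, $\nu(E)=\prod_j(E_j+1)$, where the $E_j$ are the base-$p$ digits of $E$. Also, if $P$ is a power of $p$ and $0\le E<P$, then
\begin{equation}\label{eq:lucas}
L_{E+PE'}(f)=L_E(f)L_{E'}(f^P).
\end{equation}

The first lemma is a linear form of Pl\"unnecke's inequality. The proof is that of Petridis \cite{Pet}; see Lecouvey \cite{Lec} for field extensions.

\begin{lemma}\label{lem:plun}
If $\cM\ne0$ and $\dim\cM\cN\le\rho\dim\cM$, then there is a nonzero $f\in\cM$ such that $\dim(f\cN^j)\le\rho^j\dim\cM$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Choose a nonzero subspace $\cX\subseteq\cM$ minimizing $\rho_0=\dim\cX\cN/\dim\cX$, so that $\rho_0\le\rho$. We show by induction on $\dim\cC$ that
\[
\dim\cC\cX\cN\le\rho_0\dim\cC\cX
\]
for every space $\cC$. Write $\cC=\cC_0+Kg$ and let $\cY=\{x\in\cX:gx\in\cC_0\cX\}$. Multiplication by $g$ maps $\cX$ onto $\cC\cX/\cC_0\cX$ with kernel $\cY$. It also maps $\cX\cN$ onto $\cC\cX\cN/\cC_0\cX\cN$, with kernel containing $\cY\cN$. Since $\dim\cX\cN-\dim\cY\cN\le\rho_0(\dim\cX-\dim\cY)$, the induction step follows. Taking $\cC$ to be successive powers of $\cN$ gives $\dim\cX\cN^j\le\rho^j\dim\cX$, so any nonzero $f\in\cX$ will do.
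\end{proof}

The next lemma saves a factor $J$ over the obvious bound. It extends the reduction in \cite[Section 3.2]{Coc} past the characteristic.

\begin{lemma}\label{lem:rec}
For $J\ge1$ and $E\ge0$ we have $\dim\pw fJ\pw gJH_E(f,g)\ll J(J+E)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $Q=(X-f)(X-g)$ and $Q^E=\sum_ih_iX^i$. The identity $Q\cdot(Q^E)'=EQ'Q^E$ gives
\[
i\,fg\,h_i=(i-1-E)(f+g)h_{i-1}+(2E-i+2)h_{i-2}.
\]
If $p\nmid i$, then modulo the spaces $\pw fJ\pw gJh_{i'}$ with $i'<i$, the space $\pw fJ\pw gJh_i$ is spanned by the $f^ah_i$ and $g^ah_i$ with $a<J$. The dimension in question is therefore at most $2J(2E+1)+J^2(1+2E/p)$. This proves the lemma for $J\le p+1$.

In general, let $P$ be the power of $p$ with $P\le J<pP$, and put $J'=\lfloor J/P\rfloor+2\le p+1$ and $E'=\lfloor E/P\rfloor$. Our space is contained in
\[
\pw fP\pw gP\cdot\pw{f^P}{J'}\pw{g^P}{J'}H_{E'}(f^P,g^P),
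\]
whose dimension is $\ll P^2J'(J'+E')\ll J(J+E)$.
\end{proof}

The third lemma replaces $H_E(f,g)$ by a space of polynomials in $f$ alone.

\begin{lemma}\label{lem:replace}
Suppose that $f-g$ has no zero on $\Omega$. For every space $\cM$ and all $D,E\ge1$,
\[
\nu(E)\dim\bigl(\cM\pw fD\bigr)\le(2E+D)\dim\bigl(\cM H_E(f,g)\bigr).
\]
\end{lemma}

\begin{proof}
Among the polynomials in $X$ of degree less than $D$ with coefficients in $\cM$, choose a subspace $\mathcal V$ that is mapped isomorphically onto $\cM\pw fD$ by $X\mapsto f$. Let $I=\{i:p\nmid\binom Ei\}$, and let $\Phi_i$ be the $i$th Hasse derivative of $(X-f)^E(X-g)^E$. The linear map
\[
(c_i)_{i\in I}\longmapsto\sum_{i\in I}c_i(X)\Phi_i(X)
\]
sends $\mathcal V^I$ to polynomials of degree less than $2E+D$ with coefficients in $\cM H_E(f,g)$. It suffices to show that it is injective.

Let $i$ be the largest index with $c_i\ne0$. At each point of $\Omega$, the polynomial $\Phi_{i'}$ is divisible by $(X-f)^{E-i'}$. So when the sum is expanded in powers of $X-f$, the coefficient of $(X-f)^{E-i}$ is $\binom Ei(f-g)^Ec_i(f)$. This is not the zero function.
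\end{proof}

We use B\'ezout's theorem in the following form: coprime polynomials in $K[X,Y]$ of bidegrees $(\alpha,\beta)$ and $(\alpha',\beta')$ have at most $\alpha\beta'+\alpha'\beta$ common zeros.

\begin{lemma}\label{lem:curve}
Let $f,g\in K^\Omega$ with $f$ injective, and suppose that $1\le\dim\pw fM\pw gN\le H<MN$. Then there is a nonzero $F\in K[X,Y]$ with $\deg_XF\le H/N$ and $\deg_YF\le H/M$ such that $F(f,g)$ vanishes at all but $O(H\log(MN))$ points of $\Omega$.
\end{lemma}

\begin{proof}
Identify $\Omega$ with its image in $K^2$ under $(f,g)$. Put $M_i=\lceil M/2^i\rceil$ and $N_i=\lceil N/2^i\rceil$, and let $j$ be the largest index with $M_jN_j>H$. For $0\le i\le j$, let $\cI_i$ consist of the polynomials with $\deg_X<M_i$ and $\deg_Y<N_i$ that vanish on $\Omega$, and let $F_i$ be their greatest common divisor. Since $\dim\cI_i\ge M_iN_i-H>0$, we have
\[
\deg_XF_i\le H/N_i,\qquad\deg_YF_i\le H/M_i.
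\]
The members of $F_i^{-1}\cI_i$ vanish at the points of $\Omega$ where $F_i\neq0$. They have no common factor and $K$ is infinite, so any given nonzero polynomial is coprime to one of them. By B\'ezout's theorem, at most $2M_jN_j\le8H$ points of $\Omega$ have $F_j\ne0$. Likewise, for $i<j$, at most $HN_i/N_{i+1}+HM_i/M_{i+1}\le4H$ points have $F_{i+1}=0$ and $F_i\ne0$. Take $F=F_0$.
\end{proof}

\section{A curve of small degree}\label{sec:curve}

In this section and the next, $d$ is fixed and $q=p^k\equiv1\pmod d$ tends to infinity along a sequence in which $k\ge2$, and each of $p$ and $k$ is either constant or tends to infinity. All assertions are for large $q$ in the sequence. We put $t=|G|=(q-1)/d$ and assume that
\begin{equation}\label{eq:hyp}
U,B\subseteq\F_q,\qquad B-U\subseteq G,\qquad|U|,|B|\ge q^{1/2-o(1)}.
\end{equation}
Write
\[
r=p^{\lfloor k/2\rfloor},\qquad s=q/r,\qquad\kappa=s/r\in\{1,p\},\qquad\bar x=x^r.
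\]

\begin{proposition}\label{prop:curve}
There is a nonzero $F\in K[X,Y]$ with $\deg_XF\le q^{1/20}$ and $\deg_YF\le\sqrt\kappa\,q^{1/20}$ such that $F(u,\bar u)=0$ for at least $q^{1/2-o(1)}$ elements $u\in U$.
\end{proposition}

To prove this we may pass to subsets. So let $|U|=|B|=n$, where $n$ is even, $n\le\sqrt q$, and $n=q^{1/2-o(1)}$.

\subsection{Fixed characteristic}
Suppose that $p$ is constant. Take $\Omega=U$ and write $u$ for the identity function. Let $\pi>1$ be the least power of $p$ with $\pi\equiv1\pmod d$, so that $q$ is a power of $\pi$. The integers $(\pi-1)/d$ and $(d-1)(\pi-1)/d$ have sum $\pi-1$, and we choose $w$ to be one of them with
\[
\nu(\pi-1-w)\le\nu(w).
\]Since $1\le w\le\pi-2$, we have $\nu(w)=\pi^\theta$ for a constant $\theta<1$. For a power $R$ of $\pi$, put $w_R=w(R-1)/(\pi-1)$. All base-$\pi$ digits of $w_R$ equal $w$, so
\begin{equation}\label{eq:sparse}
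\nu(R-1-w_R)\le\nu(w_R)=R^\theta.
\end{equation}
Let $S$ and $R$ be the largest powers of $\pi$ not exceeding $n/4$ and $q^{1/25}$, respectively. Put $P=q/S$ and $J=S/R$.

As $w_q=w_P+Pw_S$ is a multiple of $t$, we have
\[
(b^P-u^P)^{w_S+1}=(b-u)^{P-w_P}\qquad(b\in B).
\]
The polynomial $(X-u^P)^{w_S+1}$ has degree less than $n$, so its coefficients are linear combinations of its values at the points $b^P$. Hence $L_{w_S+1}(u^P)\subseteq L_{P-w_P}(u)$. Now
\[
w_S+1=(w_J+1)+Jw_R,\qquad P-w_P=(P/R-w_{P/R})+(P/R)(R-1-w_R).
\]
Setting $z=u^{q/R}$ and applying \eqref{eq:lucas}, we obtain
\begin{equation}\label{eq:incl1}
L_{w_J+1}(u^P)\,L_{w_R}(z)\subseteq\pw u{P/R}\,L_{R-1-w_R}(u^{P/R}).
\end{equation}

Put $\cM=\pw uJL_{w_R}(z)$ and $\cN=\pw uJL_{w_J+1}(u^P)$. Since $u=z^R$, the space $\cM$ is spanned by $JR^\theta$ distinct powers of $z$ with exponents less than $S\le n/4$. Thus $\dim\cM=JR^\theta$, and a nonzero member of $\cM$ has at most $n/4$ zeros. By \eqref{eq:sparse} and \eqref{eq:incl1},
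\[
\dim\cM\cN\le(2J+P/R)R^\theta\le q^{o(1)}\dim\cM.
\]
Let $y=u^{\pi wP}$. The space $\cN$ contains $y^i$ whenever $0\le i<J/\pi$ and all base-$\pi$ digits of $i$ are $0$ or $1$. It follows that $\cN^\pi\supseteq\pw uJ\pw y{J/\pi}$.

Let $U'$ be the support of the function given by Lemma~\ref{lem:plun}, so that $|U'|\ge3n/4$. On $U'$ we have
\[
\dim\pw uJ\pw y{J/\pi}\le q^{o(1)}JR^\theta=q^{1/2-(1-\theta)/25+o(1)}.
\]
By Lemma~\ref{lem:curve}, some nonzero $F_0$ of degree at most $q^{\theta/25+o(1)}$ vanishes at $(u,y)$ for all but $o(n)$ points of $U'$. The integer $\pi wP/r$ is $q^{o(1)}$, so $F(X,Y)=F_0(X,Y^{\pi wP/r})$ proves Proposition~\ref{prop:curve} in this case.

\subsection{Large characteristic: a dimension bound}
From now on, suppose that $p\to\infty$. The base-$p$ digits of $t$ are $\lfloor p\{p^j/d\}\rfloor$ for $0\le j<k$, so they lie between $p/d-1$ and $p-p/d$. Put $D=p^{\max\{1,\lfloor k/3\rfloor\}}\le r$ and $\hat x=\bar x^D$, and write
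\[
t=t_0+r(t_1+Dt_2),\qquad0\le t_0<r,\quad0\le t_1<D,\quad0\le t_2<s/D.
\]
With $e=r-t_0$, the relation $(b-u)^t=1$ gives
\begin{equation}\label{eq:split}
(\bar b-\bar u)^{t_1+1}(\hat b-\hat u)^{t_2}=(b-u)^e\qquad(b\in B,\ u\in U).
\end{equation}
Set
\[
C=\lceil4s/n\rceil=\sqrt\kappa\,q^{o(1)},\qquad E_1=t_1+1+C,\qquad E_2=t_2+1.
\]
If $k$ is constant, then $C\le p^{1/2+o(1)}$, so adding $1+C$ to $t_1$ only increases the last digit. If $k\to\infty$, it changes only the last $o(k)$ digits. In both cases, since $d^k=q^{o(1)}$,
\begin{equation}\label{eq:dense}
C<E_1<D,\qquad\nu(E_1)\ge Dq^{-o(1)},\qquad\nu(E_2)\ge(s/D)q^{-o(1)}.
\end{equation}

Split $U$ into disjoint halves $U_1,U_2$, let $\Omega=U_1\times U_2$, and write $u,v$ for the coordinate functions.

\begin{claim}\label{claim:dim}
Uniformly for $1\le J\le r$, we have
\[
\dim\pw uJ\pw vJH_{E_1}(\bar u,\bar v)H_{E_2}(\hat u,\hat v)\le Js\,q^{o(1)}.
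\]
\end{claim}

\begin{poc}
Since $C^2r=sq^{o(1)}$, by Lemma~\ref{lem:rec} it is enough to prove that
\begin{equation}\label{eq:incl2}
H_{E_1}(\bar u,\bar v)H_{E_2}(\hat u,\hat v)\subseteq\pw{\bar u}{C+1}\pw{\bar v}{C+1}\pw{\hat u}2\pw{\hat v}2H_e(u,v).
\end{equation}
Take a linear functional on $K^\Omega$ that annihilates the right side, and apply it to the coefficients of
\[
\Phi(Y,T)=(Y-\bar u)^{E_1}(Y-\bar v)^{E_1}(T-\hat u)^{E_2}(T-\hat v)^{E_2}.
\]
We must show that the resulting polynomial $\Psi\in K[Y,T]$ is zero.

Let $b\in B$. By \eqref{eq:split}, the first $C$ Taylor coefficients of $\Phi(Y,\hat b)$ and $\partial_T\Phi(Y,\hat b)$ at $Y=\bar b$ lie in the right side of \eqref{eq:incl2}. So $(Y-\bar b)^C$ divides $\Psi(Y,\hat b)$ and $\partial_T\Psi(Y,\hat b)$. As $Y^D-\hat b=(Y-\bar b)^D$, it also divides $\Psi(Y,Y^D)$ and $(\partial_T\Psi)(Y,Y^D)$. These two polynomials have degree less than $2D+2s\le Cn$, so both vanish. Thus $(T-Y^D)^2$ divides $\Psi$. Since $\deg_Y\Psi<2D$, we get $\Psi=0$.
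\end{poc}

\subsection{Large characteristic: the case \texorpdfstring{$k\ge3$}{k>=3}}
Here $q^{1/5}\le D\le q^{1/3}$ and $E_2<s/D$. Put
\[
J=\lfloor nD/(2s)\rfloor=D\kappa^{-1/2}q^{-o(1)},\qquad\cM=\pw uJ\pw vJH_{E_2}(\hat u,\hat v).
\]
Then $q^{1/10-o(1)}\le J\le r$. Lemma~\ref{lem:replace}, Claim~\ref{claim:dim}, and \eqref{eq:dense} give
\begin{equation}\label{eq:upper}
\dim\cM\pw{\bar u}D\le Js\,q^{o(1)}.
\end{equation}

For each $i$ with $p\nmid\binom{E_2}i$, let $h_i$ be the coefficient of $T^{2E_2-i}$ in $(T-\hat u)^{E_2}(T-\hat v)^{E_2}$. For any fixed value of $u$, it is a polynomial in $\hat v$ of degree exactly $i<s/D$. Since $v=\hat v^{s/D}$, the $J\nu(E_2)$ functions $v^ah_i$ with $0\le a<J$ are then polynomials in $\hat v$ of distinct degrees less than $Js/D\le|U_2|$. So they are linearly independent on every row $\{u\}\times U_2$. Therefore
\[
\dim\cM\pw{\bar u}D\ge J\nu(E_2)\dim\pw uJ\pw{\bar u}D.
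\]
Comparing this with \eqref{eq:upper} and using \eqref{eq:dense}, we find that $\dim\pw uJ\pw{\bar u}D\le Dq^{o(1)}$ on $U_1$. Lemma~\ref{lem:curve} yields a nonzero $F$ with $\deg_XF\le q^{o(1)}$ and $\deg_YF\le\sqrt\kappa\,q^{o(1)}$ such that $F(u,\bar u)=0$ for all but $q^{1/3+o(1)}$ elements of $U_1$, as required.

\subsection{Large characteristic: the case \texorpdfstring{$k=2$}{k=2}}
Here $r=s=D=p$, and the preceding bound is trivial. We refine the proof of Lemma~\ref{lem:replace} by counting multiplicities. Put $E=E_1$, $J=\lfloor q^{1/40}\rfloor$, and $h=J^2$, so that $h\le p/d\le E<p-h$. Suppose that Proposition~\ref{prop:curve} fails. Then
\begin{equation}\label{eq:indep}
\text{the functions }v^a\bar v^l\ (0\le a<J,\ 0\le l<h)\text{ are linearly independent on }U_2.
\end{equation}

Consider the equation
\begin{equation}\label{eq:ode}
\sum_{i=0}^Ec_i(Y,u,v)\,\partial_Y^i\bigl((Y-\bar u)^E(Y-\bar v)^E\bigr)=0\quad\text{in }K^\Omega[Y],
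\end{equation}
where $c_i\in K[Y,X,V]$ has degree less than $p$ in $Y$ and less than $J$ in each of $X$ and $V$. There are at least $p^2J^2/d$ unknown coefficients. Since $1\in H_{E_2}(\hat u,\hat v)$, Claim~\ref{claim:dim} shows that \eqref{eq:ode} imposes at most $3p\cdot Jp^{1+o(1)}$ linear conditions. Fix a nonzero solution, and let $I$ be the largest index with $c_I\ne0$.

\begin{claim}\label{claim:mult}
For every $u\in U_1$, the polynomial $c_I(Y,u,V)$ is divisible by $(Y-\bar u)^h$.
\end{claim}

\begin{poc}
Suppose that this fails for some $u$. Put $z=Y-\bar u$ and $c_i(Y,u,V)=\sum_jc_{ij}(V)z^j$, with $c_{ij}=0$ for $j<0$. Writing $(T)_i=T(T-1)\cdots(T-i+1)$, define
\[
\Theta_\mu(T,V)=\sum_ic_{i,i+\mu}(V)\,(T)_i\qquad(\mu\in\mathbb Z).
\]
The operator in \eqref{eq:ode} sends $z^N$ to $\sum_\mu\Theta_\mu(N,v)z^{N+\mu}$. Let $\mu$ be the least index with $\Theta_\mu\ne0$. By assumption $\mu\le h-1-I$, so only the indices $i$ with $i_0:=\max\{0,I-h+1\}\le i\le I$ occur in $\Theta_\mu$. Hence $\Theta_\mu/(T)_{i_0}$ is a nonzero polynomial of degree less than $h$ in $T$.

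For $0\le l<h$, the coefficient of $z^{E+\mu+l}$ in \eqref{eq:ode}, divided by $(\bar u-\bar v)^{E-l}$, gives
\[
\sum_{j=0}^l\binom Ej(\bar u-\bar v)^{l-j}\,\Theta_{\mu+l-j}(E+j,v)=0\qquad(v\in U_2).
\]
By \eqref{eq:indep}, the term with $j=l$ vanishes identically, so $\Theta_\mu(E+l,V)=0$. Since $i_0\le E+l<p$, we have $(E+l)_{i_0}\ne0$. Thus $\Theta_\mu/(T)_{i_0}$ has $h$ distinct roots in $T$, which is impossible.
\end{poc}

We finish with a Wronskian count, as in \cite{GK} and \cite[Section 4.3]{Coc}. Let $c(Y,X)$ be a nonzero coefficient of $c_I$ as a polynomial in $V$. Its coefficients with respect to $X$ span a subspace of $K[Y]$ of dimension at most $J$. This subspace has a basis with distinct degrees less than $p$, so its Wronskian is nonzero and has degree less than $Jp$.

For all but at most $J$ elements $u\in U_1$, the polynomial $c(Y,u)$ is a nonzero member of the subspace. By Claim~\ref{claim:mult}, the Wronskian then vanishes to order at least $h-J$ at $\bar u$. Hence $(n/2-J)(J^2-J)<Jp$, which is false because $n=p^{1-o(1)}$ and $J\sim p^{1/20}$. This completes the proof of Proposition~\ref{prop:curve}.\hfill$\square$

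\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

Suppose that the theorem fails for some $d$. Then there is a sequence of counterexamples with $q\to\infty$ and $c\to0$. After a dilation, they satisfy \eqref{eq:hyp}. Theorem~\ref{thm:Coc} excludes $k=1$, so along a subsequence we are in the setting of Section~\ref{sec:curve}. We show that the conclusion of the theorem eventually holds along this subsequence. Let $\chi$ be a character of $\F_q^*$ of order $d$, with $\chi(0)=0$.

The polynomial in Proposition~\ref{prop:curve} has bidegree $(\alpha,\beta)$ with $\kappa\alpha^2+\beta^2\le2\kappa q^{1/10}\le2q^{13/30}$. For each of its irreducible factors $F$, define
\[
F^*(X,Y)=F^{(s)}(Y^\kappa,X),
\]
where $F^{(s)}$ is obtained by raising the coefficients of $F$ to the power $s$. If $x\in\F_q$ and $F(x,\bar x)=0$, then $F^*(x,\bar x)=F(x,\bar x)^s=0$. If $F$ has bidegree $(\alpha',\beta')$, then $F^*$ has bidegree $(\beta',\kappa\alpha')$. So when $F\nmid F^*$ there are at most $\kappa\alpha'^2+\beta'^2$ such $x$. Together, these factors account for at most $2q^{13/30}$ elements of $U$. Hence some factor satisfies $F\mid F^*$.

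The map $(X,Y)\mapsto(Y^\kappa,X)$ is a Zariski homeomorphism of $K^2$, so the zero set of $F^*$ is irreducible. Thus $F\mid F^*$ forces $F^*$ to be a constant multiple of some power $F^l$. Then $\beta'=l\alpha'$ and $\kappa\alpha'=l\beta'$, whence $\kappa=l^2$. We conclude that $\kappa=l=1$ and $q=r^2$.

There are now at most $2q^{1/20}$ factors. We may therefore fix an irreducible $F$ of bidegree $(\delta,\delta)$, with $1\le\delta\le q^{1/20}$, such that $F^*$ is proportional to $F$ and the set $\Lambda=\{x\in\F_q:F(x,\bar x)=0\}$ satisfies
\begin{equation}\label{eq:Lambda}
q^{9/20-o(1)}\le|U\cap\Lambda|\le|\Lambda|\le\delta(r+1).
\end{equation}
The last inequality holds because $F(X,X^r)\ne0$. Let $B'$ be the set of $b\in B$ for which $F(b,Y)$ has a simple root $y_b\in K$ different from $\bar b$, and fix one such root for each $b\in B'$.

\begin{claim}\label{claim:weil}
If $b,b'\in B'$ satisfy $b'\ne b$ and $\overline{b'}\ne y_b$, then
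\[
\sum_{x\in\Lambda}\chi(b-x)\overline{\chi(b'-x)}\ll_d\delta^2\sqrt r.
\]
\end{claim}

\begin{poc}
On the curve $F=0$, consider $\phi=(X-b)/(X-b')$ and $\psi=(Y-\bar b)/(Y-\overline{b'})$. At the smooth point $(b,y_b)$, the function $\phi$ has a simple zero and $\psi$ is a unit. Since $F^*$ is proportional to $F$, the roles are exchanged at the smooth point $(y_b^r,\bar b)$. By Kummer theory, for each $\xi\in\F_q^*$ the conditions
\[
F(X,Y)=0,\qquad S^d=\xi\phi,\qquad T^d=\bar\xi\psi,\qquad ST\ne0
\]
define an irreducible curve over $K$, of degree $O_d(\delta)$.

This curve is preserved by $(X,Y,S,T)\mapsto(Y^r,X^r,T^r,S^r)$, which is the usual Frobenius map over $\F_r$ after a linear change of coordinates. By Weil's bound for possibly singular curves \cite{AP}, the map has $r+O_d(\delta^2\sqrt r)$ fixed points on the curve. They are the points $(x,\bar x,y,\bar y)$ with $x\in\Lambda\setminus\{b,b'\}$, $y\in\F_q^*$, and $y^d=\xi\phi(x)$. So each coset of $G$ contains $\phi(x)$ for $r/d+O_d(\delta^2\sqrt r)$ elements $x\in\Lambda$, and the claim follows.
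\end{poc}

Claim~\ref{claim:weil} excludes at most two values of $b'$ for each $b$. Hence
\[
|U\cap\Lambda|\,|B'|^2\le\sum_{x\in\Lambda}\Bigl|\sum_{b\in B'}\chi(b-x)\Bigr|^2\le2|B'||\Lambda|+O_d\bigl(|B'|^2q^{7/20}\bigr),
\]
and \eqref{eq:Lambda} gives $|B'|\le q^{1/10+o(1)}$.

If $\partial_YF=0$, then by symmetry $\partial_XF=0$ and $F$ is a $p$th power. So $\partial_YF\ne0$, and $F(b,Y)$ has $\delta$ distinct roots for all but $O(\delta^2)$ values of $b$. For such $b\in B\setminus B'$, the only root is $\bar b$. Therefore $\delta=1$ and $|B\setminus\Lambda|\le q^{1/10+o(1)}$.

Since $\delta=1$, the map $x\mapsto x^r$ agrees on $\Lambda$ with a M\"obius transformation. All cross-ratios of points of $\Lambda$ thus lie in $\F_r$, so $\Lambda$ is contained in a circle $\Gamma$. Applying the same argument to the pair $(-B,-U)$, we find a circle containing all but $q^{1/10+o(1)}$ elements of $U$. By \eqref{eq:Lambda} it shares three points with $\Gamma$, so it equals $\Gamma$.

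It remains to prove that $d\mid r+1$. A M\"obius transformation multiplies $b-u$ by the product of a function of $b$ and a function of $u$. Mapping $\Gamma$ to $\F_r\cup\{\infty\}$, we obtain sets $X,Y\subseteq\F_r$ of size $r^{1-o(1)}$ and complex numbers $\alpha_x,\beta_y$ of modulus $1$ with
\[
\sum_{x\in X,\,y\in Y}\alpha_x\beta_y\chi(y-x)=|X||Y|.
\]
If $\chi$ were nontrivial on $\F_r^*$, the Cauchy--Schwarz inequality and orthogonality would bound this sum by $\sqrt{r|X||Y|}$, a contradiction. So $\F_r^*\subseteq G$, that is, $d\mid r+1$.\hfill$\square$

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $q$ be large in terms of $d$, and let $\chi$ have order $d$. Suppose that $2\le n=|A|\le m=|B|$ and that
\[
AB=(G-\lambda)\setminus\{0\}\qquad\text{or}\qquad A+B=G.
\]
In the first case, put $U=\{-\lambda/a:a\in A\}$ and $\alpha(u)=\chi(-u/\lambda)$. In the second, put $U=-A$ and $\alpha(u)=1$. In both cases $nm\ge q/(2d)$ and
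\begin{equation}\label{eq:rankone}
\chi(b-u)=\alpha(u)\ne0\qquad(b\in B,\ u\in U).
\end{equation}
In particular, $U\cap B=\emptyset$. The next estimate is standard (compare \cite{Shp} and \cite[Proposition 3.4]{KYY}); we give a proof valid for all $q$.

\begin{claim}\label{claim:size}
We have $\sqrt q/(12d)\le n\le m\le6\sqrt q$.
\end{claim}

\begin{poc}
Suppose first that $n<12d$. In the multiplicative case, the polynomials $\gamma X+\lambda$ with $\gamma\in A/A$ have distinct roots. By Weil's bound \cite[Theorem 5.41]{LN}, there is an $x\ne0$ such that $\gamma x+\lambda\in G$ for $\gamma=1$ and for no other $\gamma\in A/A$. Then $x=ab$ with $a\in A$ and $b\in B$, but $a'b+\lambda\notin G$ for $a'\in A\setminus\{a\}$, a contradiction. The additive case is the same, using the polynomials $X+\gamma$ with $\gamma\in A-A$.

So $n\ge12d$. By \eqref{eq:rankone} and Weil's bound,
\[
mn^4\le\sum_{x\in\F_q}\Bigl|\sum_{u\in U}\overline{\alpha(u)}\chi(x-u)\Bigr|^4\le3n^2q+3n^4\sqrt q.
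\]
As $3q/n^2\le q/(4dn)\le m/2$, we get $m\le6\sqrt q$, and the bound on $n$ follows.
\end{poc}

Partition $U$ into at most $d$ classes according to the value of $\alpha$. Apply Theorem~\ref{thm:structure} to $B$ and each class of size at least $q^{1/2-c}$; by Claim~\ref{claim:size}, there is such a class. We find that $q=r^2$ with $d\mid r+1$. The resulting circles each contain almost all of $B$, so they are a single circle $\Gamma$. The sets $U_0=U\cap\Gamma$ and $B_0=B\cap\Gamma$ omit only $o(r)$ elements of $U$ and $B$. Let $\Sigma=B_0/U_0$ in the multiplicative case and $\Sigma=B_0-U_0$ in the additive case. Since only $o(q)$ pairs have been discarded,
\begin{equation}\label{eq:cover}
|U_0||B_0|\ge|\Sigma|\ge(1/d-o(1))r^2.
\end{equation}

An affine $\F_r$-line that avoids $0$ meets each coset of $\F_r^*$ at most once. As $\F_r^*\subseteq G$, it meets each coset of $G$ in at most $(r+1)/d$ points. There are three cases.
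\begin{enumerate}
\item Suppose that $\infty\notin\Gamma$, and fix $u\in U_0$. The map $x\mapsto1/(x-u)$ sends $\Gamma\setminus\{u\}$ to a line that avoids $0$. By \eqref{eq:rankone}, it sends $B_0$ into one coset of $G$. Hence $|B_0|\le(r+1)/d$.
\item Suppose that we are in the multiplicative case and $0\notin\Gamma$, and fix $b\in B_0$. The map $x\mapsto x/(b-x)$ sends $\Gamma\setminus\{b\}$ to a line that avoids $0$, and it sends $U_0$ into $-\lambda G$. Hence $|U_0|\le(r+1)/d$.
\item Otherwise $\Gamma\setminus\{\infty\}$ is a line, which passes through $0$ in the multiplicative case. Then $|\Sigma|\le r$, contrary to \eqref{eq:cover}.
\end{enumerate}
Since $U_0$ and $B_0$ are disjoint subsets of $\Gamma$, we have $|U_0|+|B_0|\le r+1$. So in the first two cases
\[
|U_0||B_0|\le\frac1d\Bigl(1-\frac1d\Bigr)(r+1)^2,
\]
which again contradicts \eqref{eq:cover}.\hfill$\square$

\section{Proof of Theorem~\ref{thm:prime}}\label{sec:prime}

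We quote the part of Cochrane's argument that applies to arbitrary sets.

\begin{lemma}[{\cite[Section 3.2 and Lemma 4.1]{Coc}}]\label{lem:Coc}
Let $t$ be the order of a proper subgroup of $\F_p^*$, let $A\subseteq\F_p$, and let $e,J$ be positive integers with $|A|\le J\le t/100$ and $eJ\le|A|^2/600$. Define $W_l\in\F_p(T,u,v)$ by
\[
(T+u-Z)^{-t}(T+v-Z)^{-t}=\sum_{l\ge0}W_lZ^l.
\]
\begin{enumerate}
\item The $\F_p[T]$-module generated by the functions $u^iv^jW_l$, with $0\le i,j<e$ and $0\le l<J$, is generated by at most $e^2+2eJ$ of them, say $M_1,\dots,M_L$.
\item No nonzero element of the $\F_p(T)$-span of $M_1,\dots,M_L$ and the monomials $u^iv^j$, $0\le i,j<e$, vanishes for all $(u,v)\in A\times A$.
\end{enumerate}
\end{lemma}

Suppose that there are counterexamples to Theorem~\ref{thm:prime} for a sequence of primes $p\to\infty$. By Theorem~\ref{thm:KYY}, they have $\lambda\notin G$ and $AB=G-\lambda$. Write $t=|G|$ and $2\le n=|A|\le m=|B|$. Passing to a subsequence, we may assume that $t$ is constant or that $t\to\infty$.

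\medskip\noindent\textbf{Case 1: $t$ is constant.}
By the Lefschetz principle there is a nontrivial decomposition $AB=G-\lambda$ over $\C$, where $G$ is the group of $t$th roots of unity and $\lambda\notin G\cup\{0\}$. As in \cite[Section 5]{KYY26}, the set $B$ lies on two distinct Euclidean circles $|az+\lambda|=1$, and likewise for $A$. So $A=\{a_1,a_2\}$ and $B=\{b_1,b_2\}$.

If $t=2$, then $a_2=-a_1$, so the elements of $G-\lambda$ sum to zero and $\lambda=0$. If $t\ge3$, we use that $AB$ is preserved by $z\mapsto\gamma/z$, where $\gamma=a_1a_2b_1b_2$. This gives
\[
(\gamma+\lambda z)^t-z^t=(\lambda^t-1)\bigl((z+\lambda)^t-1\bigr).
\]
Comparing the coefficients of $z$ and $z^2$, we get $\gamma=\lambda^2$ and then $\lambda^t=\lambda^t-1$. Both alternatives are impossible.

\medskip\noindent\textbf{Case 2: $t\to\infty$.}
The proof of the next claim follows \cite[Proposition 3.1]{Coc}, except that the coset of $G$ may now vary from point to point.

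\begin{claim}
We have $n<400000$.
\end{claim}

\begin{poc}
Suppose not. By \eqref{eq:KYY} we have $n(m-1)\le t\le nm$, so Lemma~\ref{lem:Coc} applies with $J=8n$ and $e=64$. For $b\in B$ put $x_b=\lambda/b$, so that $(x_b+a)^{-t}=b^t$ for all $a\in A$. Let $\Delta=\prod_{b\in B}(T-x_b)^J$. Choose $Y_l\in\F_p[T]$ with
\[
Y_l\equiv b^{-2t}(T-x_b)^l\pmod{(T-x_b)^J}\qquad(b\in B).
\]
Substituting $Z=T-x_b$ in the definition of $W_l$ shows that $\sum_{l<J}Y_lW_l\equiv1\pmod\Delta$ for every $(u,v)\in A\times A$.

Let $Q=\sum_{0\le i,j<e}Q_{ij}(T)u^iv^j$ with $\deg Q_{ij}<mJ-2t-2J$. Express $Q\sum_{l<J}Y_lW_l$ in terms of $M_1,\dots,M_L$, linearly in $Q$, and let $P_1,\dots,P_L$ be the remainders of the coefficients modulo $\Delta$. Requiring $\deg P_i<mJ-2J$ for all $i$ imposes at most $2J(e^2+2eJ)$ linear conditions. This is less than the number $e^2(mJ-2t-2J)$ of unknowns, because
\[
mJ-2t-4J\ge6nm-32n>4n^2=4J^2/e.
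\]
Take a nonzero solution $Q$ and put $F=Q-\sum_iP_iM_i$. Each $M_i$ has negative degree in $u$, so $F\ne0$. For $(u,v)\in A\times A$, however, $((T+u)(T+v))^{t+J}F$ is a polynomial in $T$ of degree less than $mJ$ that is divisible by $\Delta$. It is therefore zero, contrary to Lemma~\ref{lem:Coc}(2).
\end{poc}

It follows that $m\gg t$. Let $d=(p-1)/t$, and let $\mathsf E$ be the number of solutions of $g_1+g_2=g_3+g_4$ in $G$. Heath-Brown and Konyagin \cite{HBK} proved that $\mathsf E\ll t^{5/2}$ for $t<p^{2/3}$, while Gauss sums give $\mathsf E\le t^4/p+pt$ for all $t$. Thus $\mathsf E\ll t^{5/2}+t^3/d$.

For distinct $a_1,a_2\in A$ and every $b\in B$, we have
\[
a_2(a_1b+\lambda)-a_1(a_2b+\lambda)=(a_2-a_1)\lambda\ne0.
\]
So each element of $(a_2-a_1)\lambda G$ has at least $m$ representations in $a_2G-a_1G$, and the Cauchy--Schwarz inequality gives $\mathsf E\ge tm^2\gg t^3$. Hence $d$ is bounded along the sequence, which contradicts Theorem~\ref{thm:main}.\hfill$\square$

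\begin{thebibliography}{99}

\bibitem{AP} Y.~Aubry and M.~Perret. A Weil theorem for singular curves. In \emph{Arithmetic, geometry and coding theory (Luminy, 1993)}, pages 1--7. de Gruyter, 1996.

\bibitem{Bom} E.~Bombieri. Counting points on curves over finite fields (d'apr\`es S.~A.~Stepanov). \emph{S\'eminaire Bourbaki}, 1972/73, Exp.~430.

\bibitem{Coc} A.~Cochrane. Breaking the square-root barrier for Paley cliques and bilinear character sums. arXiv:2612.36673, 2026.

\bibitem{CCS} A.~Cochrane, T.~Cochrane, and C.~Spencer. Stepanov's method and uniform sumset estimates in arbitrary finite fields. arXiv:2611.28533, 2026.

\bibitem{CYY} A.~Cochrane, C.~H. Yip, and S.~Yoo. Additive decompositions of multiplicative subgroups via differential identities. arXiv:2608.02568, 2026.

\bibitem{GK} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica}, 36:161--185, 2016.

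\bibitem{HP} B.~Hanson and G.~Petridis. Refined estimates concerning sumsets contained in the roots of unity. \emph{Proc. Lond. Math. Soc. (3)}, 122:353--358, 2021.

\bibitem{HBK} D.~R. Heath-Brown and S.~Konyagin. New bounds for Gauss sums derived from $k$th powers, and for Heilbronn's exponential sum. \emph{Q. J. Math.}, 51:221--235, 2000.

\bibitem{Kal} A.~Kalmynin. On additive irreducibility of multiplicative subgroups. arXiv:2504.10202, 2025.

\bibitem{KYY} S.~Kim, C.~H. Yip, and S.~Yoo. Diophantine tuples and multiplicative structure of shifted multiplicative subgroups. arXiv:2309.09124.

\bibitem{KYY26} S.~Kim, C.~H. Yip, and S.~Yoo. Multiplicative irreducibility of shifted multiplicative subgroups. \emph{J. Lond. Math. Soc. (2)}, 114(3):e70688, 2026. arXiv:2602.20919.

\bibitem{Lec} C.~Lecouvey. Pl\"unnecke and Kneser type theorems for dimension estimates. \emph{Combinatorica}, 34:331--358, 2014.

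\bibitem{LN} R.~Lidl and H.~Niederreiter. \emph{Finite fields}. Cambridge University Press, second edition, 1997.

\bibitem{Pet} G.~Petridis. New proofs of Pl\"unnecke-type estimates for product sets in groups. \emph{Combinatorica}, 32:721--733, 2012.

\bibitem{RT} M.~Rudnev and F.~Tyrrell. Multiplicative subgroups of prime fields are not sumsets. arXiv:2607.24270, 2026.

\bibitem{S12} A.~S\'ark\"ozy. On additive decompositions of the set of quadratic residues modulo $p$. \emph{Acta Arith.}, 155:41--51, 2012.

\bibitem{S14} A.~S\'ark\"ozy. On multiplicative decompositions of the set of the shifted quadratic residues modulo $p$. In \emph{Number theory, analysis, and combinatorics}, pages 295--307. de Gruyter, 2014.

\bibitem{Shp} I.~E. Shparlinski. Additive decompositions of subgroups of finite fields. \emph{SIAM J. Discrete Math.}, 27:1870--1879, 2013.

\bibitem{Yip} C.~H. Yip. Additive decompositions of large multiplicative subgroups in finite fields. \emph{Acta Arith.}, 213:97--116, 2024.

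\bibitem{Yoo} S.~Yoo. Multiplicative irreducibility of shifted multiplicative subgroups in the extremal case. arXiv:2607.24370, 2026.

\end{thebibliography}

\end{document}
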